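# The Zilber–Pink conjecture for non-complete curves in $\mathcal A_g$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $g\ge3$, and let $Z\subset\mathcal A_g$ be a Hodge generic curve over $\overline{\mathbb Q}$ that is not complete. We prove that only finitely many points of $Z$ lie on proper special subvarieties. We also prove the Zilber–Pink conjecture for such curves in every Shimura variety of abelian type with $\mathbb Q$-simple adjoint group, and Orr's conjecture on isogenies for curves in $\mathcal A_g\times\mathcal A_g$ whose two factors degenerate at a common point. The main step is a height bound, polynomial in the degree, obtained from Runge's method and a second moment argument. In full generality the proofs quote two recent preprints. Several of the main cases, including the result on Orr's conjecture, need neither.

## 1. Introduction

### 1.1. The problem and previous results

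Let $Z$ be an irreducible curve in a Shimura variety, and let $S$ be the smallest special subvariety containing it. The Zilber–Pink conjecture predicts that only finitely many points of $Z$ lie on special subvarieties of codimension at least two in $S$.

Orr proved his height bound for Siegel sets [Or18] in order to attack this conjecture. He singled out the case of isogenous pairs in $\mathcal A_g\times\mathcal A_g$ [Or18, Conjecture 1.5], and noted that the Galois bounds needed for general Shimura varieties were unknown. For curves over $\overline{\mathbb Q}$, the strongest results I know are the following.

* Habegger and Pila [HP12] treated asymmetric curves in $Y(1)^n$. Orr [Or21] obtained results on Hecke correspondences for asymmetric curves in $\mathcal A_g\times\mathcal A_g$.
* Daw and Orr, building on André's G-function method [An89], proved large Galois orbits for points of PEL type on Hodge generic curves in $\mathcal A_g$ that meet the *zero-dimensional* boundary stratum [DO23]. They also proved the conjecture for curves in $Y(1)^n$ through $(\infty,\dots,\infty)$ [DO25].
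* Papas [Pa22] and Urbanik [Ur] allowed other degenerations, for restricted classes of special subvarieties.
* Preprints of 2026 prove the conjecture for all Hodge generic curves in $\mathcal A_2$ [OAI] and in $Y(1)^3$ [Pa26]. Some further cases in $\mathcal A_3$ follow from a Lang–Trotter conjecture [DP].
* Finiteness among points of bounded degree follows from a theorem of Cadoret and Tamagawa [CT].

### 1.2. Results

We allow every $g$, every type of degeneration and every type of special subvariety.

**Theorem A.** *Let $g\ge3$. Let $Z\subset\mathcal A_g$ be a closed irreducible curve over $\overline{\mathbb Q}$ that is not complete and is not contained in a proper special subvariety. Then only finitely many points of $Z$ lie on proper special subvarieties. Equivalently, all but finitely many points of $Z$ have Mumford–Tate group $\mathrm{GSp}_{2g}$.*

**Theorem B.** *Let $g\ge2$. Let $Z\subset\mathcal A_g\times\mathcal A_g$ be an irreducible curve over $\overline{\mathbb Q}$ that is not contained in a proper special subvariety. Suppose that its closure in the square of the Satake compactification contains a point with both coordinates in the boundary. Then only finitely many points of $Z$ correspond to pairs of isogenous abelian varieties.*

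For the general statements, let $C$ be a smooth geometrically connected curve over a number field $k\subset\overline{\mathbb Q}\subset\mathbb C$, with smooth completion $\overline C$. Let $A\to C$ be a non-isotrivial principally polarised abelian scheme with full level 3 structure. Write $G$ for its generic Mumford–Tate group and $G_s\subset G$ for the Mumford–Tate group of the fibre $A_s$.

The local monodromy at $t\in\overline C\smallsetminus C$ has the form $1+N_t$, where $N_t^2=0$ and $N_t\in\operatorname{Lie}G^{\rm der}$. The rank of $N_t$ is the toric rank of the degeneration. We say that a $\mathbb Q$-simple factor of $G^{\rm ad}$ *degenerates at $t$* if $N_t$ has a non-zero component in it. Let $G^{(t)}$ be the product of these factors. We call $s\in C(\overline{\mathbb Q})$ *exceptional for $t$* if $G_s\to G^{(t)}$ is not surjective.

**Theorem C.** *Let $h$ be a Weil height attached to an ample divisor on $\overline C$. There are constants $c,\kappa$ such that every point $s$ that is exceptional for some $t$ satisfies*
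$$h(s)\le c\,[k(s):k]^{\kappa}.$$

There is no codimension condition in Theorem C. Combined with [MW], it gives the large Galois orbits bound $[k(s):k]\gg|\operatorname{disc}\operatorname{End}A_s|^{\delta}$ for these points, with $\delta>0$.

Let $S\subset\mathcal A_g$ be the smallest special subvariety containing the image of $C$, and $S_s$ the smallest one containing the image of $s$.

**Theorem D.** *Suppose that any two $\mathbb Q$-simple factors of $G^{\rm ad}$, not necessarily distinct, degenerate at a common point. Then only finitely many $s\in C(\overline{\mathbb Q})$ satisfy $\dim S_s\le\dim S-2$.*

*In particular, the Zilber–Pink conjecture holds for every closed, non-complete, Hodge generic curve over $\overline{\mathbb Q}$ in a Shimura variety of abelian type with $\mathbb Q$-simple adjoint group.*

This covers Hilbert modular varieties, unitary Shimura varieties and moduli spaces of polarised K3 surfaces. The method does not treat complete curves. Nor does it treat Orr's conjecture when the two factors never degenerate together.

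### 1.3. Two recent inputs

We quote the following two statements from preprints.

**(H)** [BBDU, Theorem 4.1]. *Fix $g$ and a tensor construction $W$ of weight zero. Let $B$ be a principally polarised abelian variety of dimension $g$ over a number field $K$, with Faltings height $h_F(B)$. Then the lattice of integral Hodge classes in $W(H_1(B,\mathbb Z))$ has discriminant at most $c\max([K:\mathbb Q],h_F(B))^{\kappa}$, where $c,\kappa$ depend only on $g$ and $W$.*

For $W=\operatorname{End}$, this is the published theorem of Masser and Wüstholz [MW].

**(Q)** [CuT]; see also [Liu]. *There is $\delta_0>0$ such that no Dedekind zeta function has a zero with real part greater than $1-\delta_0$.*

This quasi-Riemann hypothesis is also a consequence of GRH. We use it only in §6.3, to find small primes of degree one.

The following cases use **neither preprint**:

1. Theorem B.
2. Theorem C when $G=\mathrm{GSp}_{2g}$ and some degeneration has toric rank at least 2.
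3. In Theorem A, the finiteness of the points whose endomorphism algebra is not a totally real field. This includes all non-simple points.
4. In Theorem A, the finiteness of the points with $\operatorname{End}\ne\mathbb Z$, if some degeneration has toric rank at least 2.

If some degeneration has toric rank at least 2, then all of Theorem A holds without (Q).

For example, let $F\in\overline{\mathbb Q}[X]$ be squarefree of degree $2g\ge6$. The Jacobians of the curves $Y^2=F(X)(X-\lambda)$ have Zariski dense monodromy in $\mathrm{Sp}_{2g}$ [Ha], and they degenerate at the roots of $F$. By case 3, only finitely many $\lambda\in\overline{\mathbb Q}$ give a non-simple Jacobian. For $\lambda$ in a fixed number field this is a result of [EEHK].

### 1.4. The idea

The height of $s$ is the sum, over all places $v$, of the $v$-adic proximity of $s$ to $t$. Dividing by the height gives a probability measure on places. At a place of proximity, a lift of $s$ to the level $\ell$ cover is close to one cusp. We show that this cusp is almost uniformly distributed, and that different primes $\ell$ give almost pairwise independent cusps.

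If $s$ is exceptional of degree $d$, then almost all of the measure lies on $O(d)$ places of $k(s)$. Each prime $\ell$ at which Galois acts intransitively on the cusps yields a non-constant function on these places. A probability space with $O(d)$ points carries only $O(d)$ pairwise independent non-constant functions. So the error terms cannot be small, and this bounds the height.

The equidistribution step is a uniform version of Weil's decomposition theorem, as developed by Sprindžuk, Bombieri [Bo] and Dèbes. The use of Galois orbits of cusps is Runge's method, as applied to modular curves by Bilu and Parent [BP]. The final counting step follows the Pila–Zannier strategy, in the form used in [HP16] and [OAI].

## 2. Set-up

In §§2–6 we fix $t$ with $N=N_t\neq0$, and "exceptional" means exceptional for $t$. We may enlarge $k$, replace $C$ by a finite cover and remove finitely many points. So we may assume the following.

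* There is $x\in k(C)$ whose only pole is $t$, of order $e$, and $x\colon C\to U$ is finite étale onto an open set $U\subset\mathbb A^1$.
* $A$ is embedded in $\mathbb P^a\times C$ by a symmetric line bundle.

Fix a base point $b$ and put $\Lambda=H_1(A_b(\mathbb C),\mathbb Z)$. Let $\Gamma\subset\mathrm{GL}(\Lambda)$ be the monodromy group and $M$ its Zariski closure. After passing to a cover, $M$ is a connected normal subgroup of $G^{\rm der}$ [An92], and $\Gamma$ lies in the image of $M^{\rm sc}(\mathbb Q)$, where $M^{\rm sc}$ is the simply connected cover.

Write $\mathfrak g,\mathfrak g_s$ for the Lie algebras of $G,G_s$. Let $\mathfrak n\simeq\operatorname{Lie}G^{(t)}$ be the ideal of $\mathfrak g$ generated by $N$. It is spanned by the $\Gamma$-conjugates of $N$. Put $T=1+N$ and $r=\operatorname{rank}N$.

Let $Y$ be the $G$-orbit of $\operatorname{im}N$ in the Grassmannian of $\Lambda_{\mathbb Q}$. The filtration $\operatorname{im}N\subset(\operatorname{im}N)^\perp=\ker N$ is defined by the semisimple element of an $\mathfrak{sl}_2$-triple containing $N$. Its stabiliser is therefore parabolic, and $Y$ is a flag variety on which $G$ acts through a faithful action of $G^{(t)}$.

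Let $\Gamma_n$ be the image of $\Gamma$ in $\mathrm{GL}(\Lambda/n)$. Define
$$\mathcal N_n=\{\gamma\langle T\rangle\gamma^{-1}:\gamma\in\Gamma_n\},$$
a set of cyclic subgroups of $\Gamma_n$.

The letters $\ell,\ell'$ always denote primes greater than a sufficiently large constant $\ell_0$ depending only on the family. By strong approximation [No], $\Gamma_\ell$ is the image of $M^{\rm sc}(\mathbb F_\ell)$, and $\Gamma_{\ell\ell'}=\Gamma_\ell\times\Gamma_{\ell'}$ for $\ell\ne\ell'$. Hence
$$\mathcal N_{\ell\ell'}=\mathcal N_\ell\times\mathcal N_{\ell'}.\tag{1}$$
Also $\Gamma_\ell$ has bounded index in $M(\mathbb F_\ell)$, and by Lang's theorem it is transitive on $Y(\mathbb F_\ell)$. So we have a surjection
$$\mathcal N_\ell\to Y(\mathbb F_\ell),\qquad\langle1+N'\rangle\mapsto\operatorname{im}N'.\tag{2}$$

For $s\in C(\overline{\mathbb Q})$ put
$$K=k(s),\qquad d=[K:k],\qquad h=\max(1,h(x(s))),$$
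where $h(x(s))$ is the absolute logarithmic height. A path from $b$ to $s$ identifies $H_1(A_s(\mathbb C),\mathbb Z)$ with $\Lambda$, and gives a representation
$$\rho\colon\operatorname{Gal}(\overline{\mathbb Q}/K)\to\mathrm{GL}(\Lambda\otimes\widehat{\mathbb Z}).$$

By Deligne [De, 2.9 and 2.11], Galois acts through a finite group on the lattice of integral Hodge classes in each $\operatorname{End}(\Lambda)^{\otimes j}$. This action is trivial modulo 3, hence trivial. Thus
$$\text{the $\ell$-adic component of $\rho$ takes values in }G_s(\mathbb Q_\ell).\tag{3}$$

Implied constants depend only on the family and the fixed choices above. They never depend on $s$, on the path or on the level $n\ge2$.

## 3. Equidistribution of cusps

In §§3–5 we assume $h(x(s))\ge1$, since otherwise there is nothing to prove.

Let $v$ range over the places of $\overline{\mathbb Q}$, with $|\cdot|_v$ extending a standard absolute value on $\mathbb Q$. We use the usual measure $dv$: the places above a place $w\mid p$ of a number field $F$ have total mass $[F_w:\mathbb Q_p]/[F:\mathbb Q]$. Then
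$$\Pr=h^{-1}\log^+|x(s)|_v\,dv$$
is a probability measure.

### 3.1. The cusp attached to a place

Let $\mathcal C_n=\operatorname{Isom}(\Lambda/n,A[n])$. This is a finite étale cover of $C$ defined over $k$, with a right action of $\mathrm{GL}(\Lambda/n)$ also defined over $k$.

The chosen path gives a point $\tilde s\in\mathcal C_n(\overline{\mathbb Q})$ above $s$, and $\sigma\tilde s=\tilde s\rho(\sigma)$ for $\sigma\in\operatorname{Gal}(\overline{\mathbb Q}/K)$. The geometric component $C_n$ containing $\tilde s$ is a Galois cover of $C_{\overline{\mathbb Q}}$ with group $\Gamma_n$.

A *cusp* is a $\overline{\mathbb Q}$-point above $t$ on the smooth completion of $\mathcal C_n$. Sending a cusp of $C_n$ to its stabiliser gives a surjection onto $\mathcal N_n$ with fibres of equal size. The map $p\mapsto\sigma(p)\rho(\sigma)^{-1}$ permutes the cusps of $C_n$. Hence conjugation by $\rho(\sigma)$ permutes $\mathcal N_n$. We call this the Galois action on $\mathcal N_n$.

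Let $\mathcal P=\bigcup_m\overline{\mathbb Q}((x^{-1/m}))$. A *branch* is a $\mathcal P$-point of $\mathcal C_n$ above the point $x\in U(\mathcal P)$. Each branch has a centre, which is a cusp. The ramification index of $x$ at every cusp is
$$\epsilon=e\cdot(\text{order of }T\bmod n).$$
So branches are Laurent series in $\varpi=x^{-1/\epsilon}$. The substitutions $\varpi\mapsto\zeta\varpi$, with $\zeta^\epsilon=1$, permute the branches with a given centre simply transitively.

Fix a compatible system of $m$-th roots $\xi_m\in\overline{\mathbb Q}$ of $1/x(s)$. Let $\mathcal P_v\subset\mathcal P$ be the ring of series that converge $v$-adically when $\xi_m$ is substituted for $x^{-1/m}$. At archimedean places we require absolute convergence.

Call $v$ *$n$-close* if $|x(s)|_v>1$ and every branch is a $\mathcal P_v$-point of $\mathcal C_n$. In that case the finite étale cover $\mathcal C_n\to U$ splits over the domain $\mathcal P_v$. Evaluation is then a bijection from the branches to the fibre above $x(s)$. It commutes with $\mathrm{GL}(\Lambda/n)$ and respects geometric components.

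For such $v$, let $\varphi_v$ be the branch that evaluates to $\tilde s$, and let
$$I_n(v)\in\mathcal N_n$$
be the stabiliser of its centre. If $n'\mid n$, then $v$ is also $n'$-close, and $I_n(v)$ reduces to $I_{n'}(v)$.

For $\sigma\in\operatorname{Gal}(\overline{\mathbb Q}/K)$, let $\sigma$ act on $\mathcal P$ by acting on coefficients and sending $x^{-1/m}$ to $(\sigma\xi_m/\xi_m)x^{-1/m}$. This is a $k(x)$-automorphism. It carries $\mathcal P_v$ to $\mathcal P_{\sigma v}$, compatibly with evaluation. So if $v$ is $n$-close, then so is $\sigma v$, and $\sigma\varphi_v$ evaluates at $\sigma v$ to $\tilde s\rho(\sigma)$. Therefore
$$\sigma\varphi_v=\varphi_{\sigma v}\,\rho(\sigma),\qquad I_n(\sigma v)=\rho(\sigma)I_n(v)\rho(\sigma)^{-1}.\tag{4}$$
In particular, the centre of $\varphi_v$ depends only on the restriction of $v$ to some number field, so the sets of places below are measurable.

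**Proposition 3.1.** *We have $\Pr(v\text{ is not $n$-close})\le n^{O(1)}/h$. For every $\Omega\subset\mathcal N_n$,*
$$\Pr\big(v\text{ is $n$-close and }I_n(v)\in\Omega\big)=\frac{|\Omega|}{|\mathcal N_n|}+O\big(n^{O(1)}h^{-1/3}\big).$$

The essential feature is the polynomial dependence on $n$.

### 3.2. Equations for the covers

Choose a linear form $\lambda$ on $\mathbb P^a$, with integer coefficients of size $n^{O(1)}$, that vanishes at no $n$-torsion point of the generic fibre. By *coordinates* on $\mathcal C_n$ we mean the following $n^{O(1)}$ rational functions:

* a fixed set of generators of the ring $\mathcal O(C)$;
* the functions $X_i/\lambda$, evaluated at each of the $n^{2g}$ tautological torsion sections.

The torsion sections embed $\mathcal C_n$ as a closed subscheme of $C\times(\mathbb P^a)^{n^{2g}}$. So the coordinates generate $\overline{\mathbb Q}(C_n)$, and a branch whose coordinates all lie in $\mathcal P_v$ is a $\mathcal P_v$-point.

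**Lemma 3.2.** *Each coordinate $y$ satisfies an equation $R(x,y)=0$ over $k$, separable in $y$, whose degree and logarithmic height are at most $n^{O(1)}$.*

*Proof.* The Weil height and the canonical height on a fibre $A_u$ differ by $O(1+h(x(u)))$ [Si, Theorem A]. Torsion points have canonical height zero. Hence, at every algebraic point $u$ of $\mathcal C_n$ where all coordinates are regular,
$$h(y(u))\ll h(x(u))+\log n.\tag{5}$$
On each geometric component, $h(y(u))/h(x(u))$ tends to $\deg y/\deg x$ as $h(x(u))\to\infty$. So $\deg y\ll\deg x\le n^{O(1)}$.

Let $R=\sum_{i\le m}R_i(x)y^i$ be the minimal equation of $y$, with the $R_i$ coprime. Then $m$ and $\delta=\max\deg R_i$ are at most $n^{O(1)}$.

Choose $2\delta+1$ integers $j\in U$ of size $n^{O(1)}$ such that $R_m(j)\ne0$ and all coordinates are regular above $j$. By (5), the roots of $R(j,\cdot)$ have height $O(\log n)$. So the numbers $\theta_{ij}=R_i(j)/R_m(j)$ have height at most $n^{O(1)}$.

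Consider the linear system $R_i'(j)=\theta_{ij}R_m'(j)$ in polynomials $R_i'$ of degree at most $\delta$. Any solution satisfies $R_i'R_m=R_iR_m'$ identically, so it is a constant multiple of $R$. Cramer's rule now bounds the height of $R$. ∎

Let $q$ be the degree of $x$ on $C_n$, so that $C_n$ has $q/\epsilon$ cusps. Multiply each coordinate by the leading coefficient of its equation, making it integral over $k[x]$. Among the monomials of degree less than $q$ in these functions, choose a basis $b_1,\dots,b_q$ of $\overline{\mathbb Q}(C_n)$ over $\overline{\mathbb Q}(x)$.

The explicit Eisenstein theorem [BB] bounds the coefficients of a Puiseux root of a separable polynomial, at every place, by a geometric progression. The initial terms and ratios of these progressions have logarithmic height polynomial in the degree and logarithmic height of the polynomial.

Apply it to the equations in Lemma 3.2 and multiply out the resulting series. We obtain an integer $J\le n^{O(1)}$ and numbers $c_v\ge1$ with
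$$\int\log c_v\,dv\le n^{O(1)}.$$
Here $c_v$ depends only on $v|_k$, and $c_v\ge2$ at archimedean places. Along every branch, each coordinate and each $b_j$ has an expansion
$$\sum_{\nu\ge0}\beta_\nu\varpi^{\nu-J},\qquad|\beta_\nu|_v\le c_v^{\nu+1}\quad\text{for all }v.\tag{6}$$
Using the monic equations, and enlarging $J$ and $c_v$ if necessary, we also have
$$|b_j(\tilde s)|_v\le c_v\max(1,|x(s)|_v)^J.\tag{7}$$

### 3.3. Proof of Proposition 3.1

Call $v$ *deep* if $|\xi_\epsilon|_v<c_v^{-2}$. By (6), deep places are $n$-close. At every other place, $\log^+|x(s)|_v\le2\epsilon\log c_v$. So the places that are not deep have probability at most $n^{O(1)}/h$. This proves the first assertion.

For a cusp $p$ of $C_n$, let $V_p$ be the set of deep places $v$ for which $\varphi_v$ has centre $p$. Put $m(p)=\int_{V_p}\log|x(s)|_v\,dv$. We claim that
$$m(p)\le\frac{\epsilon}{q}\,h+n^{O(1)}h^{2/3}.\tag{8}$$
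There are $q/\epsilon$ cusps, and $\sum_pm(p)\ge h-n^{O(1)}$. So (8) implies the matching lower bound for each $m(p)$. Summing over the cusps with stabiliser in $\Omega$ then proves the proposition.

To prove (8), put $L=\lceil h^{1/3}\rceil$ and consider
$$\Phi=\sum_{i=0}^{L}\sum_{j=1}^qa_{ij}x^{-i}b_j .$$
Along a branch with centre $p$, write $\Phi=\sum_{\nu\ge0}\Phi_\nu\varpi^{\nu-J}$. We impose $\Phi_\nu=0$ for $\nu<qL$. The same vanishing then holds on every branch with centre $p$.

These are $qL$ linear equations in $q(L+1)$ unknowns, and their coefficients are bounded at $v$ by $c_v^{qL}$. Cramer's rule gives a non-zero algebraic solution with
$$\int\log^+\max_{i,j}|a_{ij}|_v\,dv\le n^{O(1)}L^2 .$$
The function $\Phi$ is non-zero, because the $b_j$ form a basis.

By (7) and (6) respectively, there are numbers $B_v\ge1$ with $\int\log B_v\,dv\le n^{O(1)}L^2$ such that
$$|\Phi(\tilde s)|_v\le B_v\max(1,|x(s)|_v)^J\cdot
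\begin{cases}\max(1,|x(s)|_v^{-1})^{L}&\text{for all }v,\\[2pt]
|x(s)|_v^{-qL/\epsilon}&\text{for }v\in V_p .\end{cases}$$
If $\Phi(\tilde s)\ne0$, the product formula gives
$$\frac{qL}{\epsilon}\,m(p)\le(L+J)h+n^{O(1)}L^2,$$
which implies (8).

Suppose instead that $\Phi(\tilde s)=0$. The norm of $x^L\Phi$ to $\overline{\mathbb Q}(x)$ is then a non-zero polynomial vanishing at $x(s)$. It is the product of the expansions of $x^L\Phi$ along the $q$ branches of $C_n$, and only terms with $\nu\le q(\epsilon L+J)$ contribute to it. By (6), its height is at most $n^{O(1)}L^2$. Hence $m(p)\le h\le n^{O(1)}L^2$, and (8) holds again. ∎

## 4. Exceptional points are almost integral

Choose a finite set $\Sigma$ of rational primes, containing those that divide $e$, such that the following hold over $\mathcal O_k[1/\Sigma]$:

* $U$ is the complement of the zeros of a monic polynomial;
* $C\to U$ extends to a finite étale cover;
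* $A$ extends to an abelian scheme.

**Lemma 4.1.** *Let $v$ lie above a prime $p\notin\Sigma\cup\{\ell\}$, and suppose $|x(s)|_v>1$. Then $v$ is $\ell$-close, and $I_\ell(v)=\langle1+N'\rangle$ with $N'$ in the reduction modulo $\ell$ of the lattice $\mathfrak g_s\cap\mathfrak n\cap\operatorname{End}\Lambda$.*

*Proof.* Let $n=\ell^j$, so that $p\nmid\epsilon$. Let $\mathcal O$ be the ring of integers of the completed maximal unramified extension of $k_v$.

The cover $\mathcal C_n\to U$ gives a finite étale cover of $\operatorname{Spec}\mathcal O((1/x))$, with ramification index $\epsilon$ along $1/x=0$. By Abhyankar's lemma and purity [SGA1, XIII.5], its pullback to $\mathcal O((\varpi))$ extends to an étale cover of $\operatorname{Spec}\mathcal O[[\varpi]]$. This cover splits, since $\mathcal O[[\varpi]]$ is strictly henselian. So the branches have $v$-adically bounded coefficients, which are fixed by inertia at $v$. In particular $v$ is $\ell^j$-close for every $j$.

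The groups $I_{\ell^j}(v)$ are compatible. Their inverse limit is $1+\mathbb Z_\ell N'$, where $N'=\gamma N\gamma^{-1}$ for some $\gamma$ in the $\ell$-adic closure of $\Gamma$.

Let $\sigma\in\operatorname{Gal}(\overline{\mathbb Q}/K)$ lie in the inertia group at $v$. It acts on branches by $\varpi\mapsto\zeta\varpi$, where $\zeta=\sigma\xi_\epsilon/\xi_\epsilon$. By (4), the branch $\varphi_v\rho(\sigma)=\sigma\varphi_v$ has the same centre as $\varphi_v$. So $\rho(\sigma)\bmod n$ lies in $I_n(v)$, and it is non-trivial if $\zeta\ne1$.

Since $|x(s)|_v\neq1$, the extension $K(\xi_\epsilon)/K$ is ramified at $v$ for large $j$. Hence some $\sigma$ acts on $\Lambda\otimes\mathbb Z_\ell$ as $1+\alpha N'$ with $\alpha\ne0$. By (3), $N'\in\mathfrak g_s\otimes\mathbb Q_\ell$. As $N'$ is integral and lies in $\mathfrak n\otimes\mathbb Q_\ell$, the lemma follows. ∎

**Proposition 4.2.** *There is $\delta>0$ such that, for exceptional $s$,*
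$$\Pr\big(v\text{ does not lie above }\Sigma\cup\{\infty\}\big)\ll h^{-\delta}.$$

*Proof.* Since $s$ is exceptional, $\mathfrak g_s\cap\mathfrak n\ne\mathfrak n$. So the subspace in Lemma 4.1 is killed by a non-zero linear form $\psi$ on $(\mathfrak n\cap\operatorname{End}\Lambda)/\ell$.

The $\Gamma_\ell$-conjugates of $N$ span this space. Thus $\gamma\mapsto\psi(\gamma N\gamma^{-1})$ is a non-zero function of bounded degree on the geometrically irreducible variety $M_{\mathbb F_\ell}$. It has $O(\ell^{\dim M-1})$ zeros over $\mathbb F_\ell$, so it vanishes on a proportion $O(1/\ell)$ of $\Gamma_\ell$.

By Lemma 4.1 and Proposition 3.1,
$$\Pr\big(v\text{ does not lie above }\Sigma\cup\{\ell,\infty\}\big)\ll\ell^{-1}+\ell^{O(1)}h^{-1/3}.$$
Apply this to two distinct primes $\ell\asymp h^\delta$, with $\delta$ small, and add the two bounds. ∎

## 5. The second moment argument

Call $\ell$ *intransitive for $s$* if the Galois action on $\mathcal N_\ell$ is not transitive. By (2), it suffices that the action on $Y(\mathbb F_\ell)$ is not transitive.

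Put $c_1=(|\Sigma|+1)[k:\mathbb Q]$. Then $K$ has at most $c_1d$ places above $\Sigma\cup\{\infty\}$.

**Proposition 5.1.** *Let $s$ be exceptional. If more than $c_1d$ primes $\ell$ with $\ell_0<\ell\le X$ are intransitive for $s$, then $h\le X^{O(1)}$.*

*Proof.* Let $\ell_1,\dots,\ell_m$ be these primes, so $c_1d<m\le X$. Choose non-empty proper Galois-stable subsets $\Omega_i\subset\mathcal N_{\ell_i}$, and put $p_i=|\Omega_i|/|\mathcal N_{\ell_i}|$. Since $|\mathcal N_{\ell_i}|\le X^{O(1)}$, we have $p_i(1-p_i)\ge X^{-O(1)}$. Define
$$u_i(v)=\begin{cases}\mathbf 1_{\Omega_i}(I_{\ell_i}(v))-p_i&\text{if $v$ is $\ell_i$-close},\\0&\text{otherwise.}\end{cases}$$

By (4), $u_i(v)$ depends only on $v|_K$. On the places above $\Sigma\cup\{\infty\}$, the $m$ functions $u_i$ therefore lie in a vector space of dimension at most $c_1d<m$. So their Gram matrix
$$Q_{ij}=\int_{v\text{ above }\Sigma\cup\{\infty\}}u_iu_j\,d\Pr$$
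is singular.

By Proposition 4.2, extending the integral to all places changes $Q_{ij}$ by $O(h^{-\delta})$. We may assume $\delta\le1/3$. Now apply Proposition 3.1, at level $\ell_i$ if $i=j$ and at level $\ell_i\ell_j$ otherwise. Using (1), we get
$$Q_{ii}=p_i(1-p_i)+O\big(X^{O(1)}h^{-\delta}\big),\qquad Q_{ij}=O\big(X^{O(1)}h^{-\delta}\big)\quad(i\ne j).$$
A singular matrix is not strictly diagonally dominant. Hence $X^{-O(1)}\ll mX^{O(1)}h^{-\delta}$, and so $h\le X^{O(1)}$. ∎

## 6. Intransitive primes and the proof of Theorem C

### 6.1. Cases where every large prime is intransitive

**Lemma 6.1.** *In each of the following cases, $s$ is exceptional and every $\ell>\ell_0$ is intransitive for $s$. Consequently $h\ll d^{O(1)}$.*

(a) *$G=\mathrm{GSp}_{2g}$, $r\ge2$ and $G_s\ne G$.*

(b) *$G=\mathrm{GSp}_{2g}$, $g\ge2$ and $\operatorname{End}(A_s)\otimes\mathbb Q$ is not a totally real field.*

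(c) *$A=A_1\times A_2$, $G^{\rm der}=\mathrm{Sp}_{2g}\times\mathrm{Sp}_{2g}$, both factors degenerate at $t$, and $A_{1,s}$ is isogenous to $A_{2,s}$.*

*Proof.* In each case $G^{(t)}=G^{\rm ad}$ and $G_s\not\supset G^{\rm der}$, so $s$ is exceptional. The height bound will follow from Proposition 5.1.

We first note that a subgroup of $\mathrm{GSp}_{2g}(\mathbb F_\ell)$ preserving a subspace of dimension $m$, with $0<m<2g$, is not transitive on isotropic $r$-spaces. Otherwise all such spaces would meet it in the same dimension $j$, and double counting would give
$$(\ell^j-1)(\ell^{2g}-1)=(\ell^r-1)(\ell^m-1).$$
For large $\ell$ this forces the corresponding identity of polynomials. That identity fails at a primitive $2g$-th root of unity.

(a) Here $Y$ is the variety of isotropic $r$-spaces. Galois preserves the reduction of $\mathfrak g_s\cap\mathfrak{sp}_{2g}$, a non-zero proper subspace of the adjoint module. So its projective image does not contain $\mathrm{PSp}_{2g}(\mathbb F_\ell)$.

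If this image were transitive on $Y(\mathbb F_\ell)$, we would obtain a maximal factorisation of an almost simple group with socle $\mathrm{PSp}_{2g}(\mathbb F_\ell)$, in which one factor is the stabiliser of an isotropic $r$-space. By [LPS, Theorem A], for primes $\ell>3$ this happens only when $r=1$.

(b) By (a) we may assume $r=1$, so $Y=\mathbb P^{2g-1}$. If $A_s$ is not simple, Galois preserves a non-zero proper subspace of $\Lambda/\ell$, and the opening remark applies.

If $A_s$ is simple, its Rosati involution $\dagger$ is non-trivial. Choose a primitive endomorphism $f$ with $f^\dagger=-f$. Then $w\mapsto\langle w,fw\rangle$ is a non-zero quadratic form on $\Lambda/\ell$ in at least four variables. Its zeros form a non-empty proper Galois-stable subset of $Y(\mathbb F_\ell)$.

(c) Here $Y$ consists of pairs $(V_1,V_2)$ of isotropic subspaces of fixed positive dimensions. A primitive homomorphism $f\colon A_{1,s}\to A_{2,s}$ is non-zero and Galois-equivariant on $\ell$-torsion. Choose $V_1$ with $fV_1\ne0$. The stabiliser of $V_1$ in the Galois group preserves the proper subspace $fV_1$. By the opening remark, it is not transitive on the possible $V_2$. ∎

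### 6.2. Hodge tensors

Let $W$ be either $\operatorname{End}\Lambda$ or $\operatorname{End}(\operatorname{End}\Lambda)$, and let $w$ be its rank. Cover $C(\mathbb C)$ by finitely many *charts*: relatively compact coordinate discs, and sectors in small punctured discs about the boundary points. Join each chart to $b$ by a fixed path, and use these paths from now on.

**Lemma 6.2.** *Let $s\in C(\overline{\mathbb Q})$ lie in a chart. The Hodge classes of $A_s$ in $W_{\mathbb Q}$ are spanned by a tuple $f(s)\in W^w$ whose entries are $\ll(dh)^{O(1)}$.*

*Proof.* The standard comparison of heights gives $h_F(A_s)\ll h$. The polarisation is integral on the lattice of Hodge classes, and it induces the Hodge norm there. By (H) and Minkowski's second theorem, there are spanning integral classes of Hodge norm $\ll(dh)^{O(1)}$. For $W=\operatorname{End}\Lambda$ this uses only [MW].

On a disc, the Hodge norm is comparable to a fixed norm on $W_{\mathbb R}$. On a sector with algebraic local parameter $z$, the two norms are comparable up to a factor $\big|\log|z|\big|^{O(1)}$ [Sc]. Finally, $\big|\log|z(s)|\big|\ll dh$ by Liouville's inequality. ∎

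For the rest of §6 take $W=\operatorname{End}(\operatorname{End}\Lambda)$. Let $H_s\subset G$ be the stabiliser of $f(s)$. It contains $G_s$. It also normalises $G_s$, because it fixes the orthogonal projector of $\operatorname{End}\Lambda_{\mathbb Q}$ onto the Hodge substructure $\mathfrak g_s$.

**Lemma 6.3.** *If $s$ is exceptional, then $H_s$ has an orbit on $Y_{\overline{\mathbb Q}}$ of dimension less than $\dim Y$.*

*Proof.* We work over $\mathbb C$. Let $\mu$ be the Hodge cocharacter at $s$. Its weights on $\mathfrak g$ lie in $\{-1,0,1\}$. The Deligne splitting of the limit mixed Hodge structure at $t$ gives a $G(\mathbb C)$-conjugate of $\mu$ for which $N$ has weight $-1$.

Since $N$ is rational, its component $N_i$ in each complex simple factor $G_i$ of $G^{(t)}$ is non-zero. So each component $\mu_i$ is non-trivial.

Let $H$ be the identity component of the image of $H_s$ in $G^{(t)}$. It contains the image of $\mu$. Also $H\ne G^{(t)}$. Otherwise the image of $G_s$ would be a normal subgroup containing the image of $\mu$, hence all of $G^{(t)}$.

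It suffices to show that $H$ is not transitive on $Y$, since a closed orbit then has smaller dimension. Suppose it is transitive. As it acts faithfully, it is semisimple and adjoint.

We use the theorem of Onishchik and Demazure [Dem]. If an adjoint semisimple group acts faithfully and transitively on a flag variety $Y$, then its simple factors correspond bijectively to those of $\operatorname{Aut}^\circ Y$. Each equals the corresponding factor, except in three cases, where it is a maximal connected subgroup. Applied to both $H$ and $G^{(t)}$, this shows that for some $i$ the triple $(H_i,G_i,Y_i)$ is one of the following.

1. $(\mathrm{PSp}_{2m},\mathrm{PGL}_{2m},\mathbb P^{2m-1})$, with $m\ge2$.
2. $(\mathrm G_2,\mathrm{SO}_7,\text{the five-dimensional quadric})$.
3. $(\mathrm{SO}_{2m-1},\mathrm{PSO}_{2m},\text{a family of maximal isotropic subspaces of }\mathbb C^{2m})$, with $m\ge4$.

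Case 1 is impossible because a parabolic subgroup defined by an $\mathfrak{sl}_2$-triple is conjugate to its opposite.

Case 2 is impossible because $\mathrm G_2$ has no non-trivial cocharacter with adjoint weights in $\{-1,0,1\}$.

In case 3, $\mu_i$ is the minuscule cocharacter of $\mathrm{SO}_{2m-1}$, with weights $(1,0,\dots,0,-1)$ on $\mathbb C^{2m}$. So $N_i$ has Jordan type $(2,2,1,\dots,1)$ or $(3,1,\dots,1)$. Its parabolic subgroup is then the stabiliser of an isotropic plane or line, and not of a maximal isotropic subspace. This is a contradiction. ∎

### 6.3. Proof of Theorem C

Fix models of $G$, of $Y$ and of the action over $\mathbb Z[1/\ell_0!]$, and view $W^w$ as an affine space. For a point $f$ of this space, let $H_f$ be its stabiliser in $G$. The set
$$\mathcal E=\{(f,y)\in W^w\times Y:\dim(H_f\cdot y)<\dim Y\}$$
is constructible and independent of $s$. Write it as a finite union of subsets of affine charts, each defined by polynomial equations and one inequation $F\ne0$, all with integer coefficients.

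Let $s$ be exceptional, and put $f=f(s)$ and $\Delta=\log(3dh)$. By Lemma 6.3, the fibre of $\mathcal E$ over $f$ is non-empty.

This fibre contains a point $y$ of degree $O(1)$ and height $O(\Delta)$. Indeed, by noetherian induction $\mathcal E_{\mathbb Q}$ has a constructible subset with the same image in $W^w$ and with finite fibres. On that subset, each coordinate of $y$ is a root of a non-zero polynomial obtained by specialising, at $f$, one of finitely many fixed polynomials. Lemma 6.2 then gives the bound.

So the field $E=\mathbb Q(y)$ has bounded degree, and $\log|\operatorname{disc}E|\ll\Delta$. For all but $O(\Delta)$ primes $\ell$, the point $y$ is integral above $\ell$ and the relevant value $F(f,y)$ is a unit above $\ell$.

Suppose that such an $\ell$ lies below a prime of $E$ of degree one. Reduction gives $(\bar f,\bar y)\in\mathcal E(\mathbb F_\ell)$. The orbits $H_f\cdot y$ form a fixed constructible family, so $H_{\bar f}\cdot\bar y$ has $O(\ell^{\dim Y-1})$ points over $\mathbb F_\ell$. On the other hand, $|Y(\mathbb F_\ell)|\ge\ell^{\dim Y}$. By (3), the Galois image modulo $\ell$ lies in $H_{\bar f}(\mathbb F_\ell)$. Hence $\ell$ is intransitive for $s$, provided $\ell_0$ is large enough.

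By (Q) and the explicit formula (see [FSW]), there is a constant $c$, depending only on the bound for $[E:\mathbb Q]$, with the following property. For $X\ge c\Delta^c$, at least $X/(c\log X)$ primes up to $X$ lie below a prime of $E$ of degree one.

There are therefore more than $c_1d$ intransitive primes below some $X\ll(d\Delta)^{O(1)}$. Proposition 5.1 gives
$$h\ll\big(d\log(3dh)\big)^{O(1)},$$
and hence $h\ll d^{O(1)}$. ∎

## 7. From heights to finiteness

For a point $s$, let $\mathfrak g^{-1,1}\subset\mathfrak g_{\mathbb C}$ be the Hodge component at $s$. Let $\mathfrak a_s\subset\mathfrak g^{-1,1}$ be the subspace that kills all Hodge classes of $A_s$ in $W$.

**Proposition 7.1.** *Suppose $M=G^{\rm der}$. Let $\Xi\subset C(\overline{\mathbb Q})$ be stable under $\operatorname{Gal}(\overline{\mathbb Q}/k)$. Suppose that $h\ll d^{O(1)}$ on $\Xi$, and that $\mathfrak a_s$ has codimension at least two in $\mathfrak g^{-1,1}$ for every $s\in\Xi$. Then $\Xi$ is finite.*

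*Proof.* Let $\check D$ be the $G(\mathbb C)$-orbit of the Hodge filtrations, and put $m=\dim\check D$. For $f\in W_{\mathbb C}^w$, let
$$Z_f=\{p\in\check D:f\in(F^0_pW_{\mathbb C})^w\}.$$
Let $\mathcal Z$ be the set of pairs $(f,p)$ such that $p\in Z_f$ and $Z_f$ has dimension at most $m-2$ at $p$. It is constructible, by semicontinuity of fibre dimension.

On each chart $B$ we have a period map $\tau\colon B\to\check D$. It is definable in $\mathbb R_{\rm an,exp}$, by the nilpotent orbit theorem [Sc].

Let $s\in\Xi\cap B$. Points of $\check D$ near $\tau(s)$ have the form $\exp(\eta)\tau(s)$ with $\eta\in\mathfrak g^{-1,1}$. Since $f(s)$ has type $(0,0)$, such a point lies in $Z_{f(s)}$ exactly when $\eta\in\mathfrak a_s$. So $(f(s),s)$ lies in the definable set
$$\mathcal X_B=\{(f,u)\in W_{\mathbb R}^w\times B:(f,\tau(u))\in\mathcal Z\}.$$

Suppose that $d$ is unbounded on $\Xi$. For each $s\in\Xi$, some chart contains $\gg d$ conjugates $s'$ of $s$. By Lemma 6.2 and the height hypothesis, the integer points $f(s')$ have size $\ll d^{O(1)}$.

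We apply [HP16, Corollary 7.2]. It says that for each $\varepsilon>0$ there is $c$ with the following property. Suppose that the points of $\mathcal X_B$ whose first coordinate is rational, of multiplicative height at most $R$, have more than $cR^\varepsilon$ distinct second coordinates. Then $\mathcal X_B$ contains a continuous definable path whose first coordinate is semialgebraic and whose second coordinate is non-constant. Taking $\varepsilon$ small and $d$ large, we obtain such a path.

The first coordinate of the path lies in a complex algebraic set of dimension at most one. The part of $\mathcal Z$ above this set has dimension at most $m-1$. Its projection to $\check D$ therefore lies in a proper closed subvariety, which contains $\tau(u)$ for uncountably many $u\in B$.

By analytic continuation, this subvariety contains the period image of the whole universal cover of $C(\mathbb C)$. In particular it contains a $\Gamma$-orbit. But $\Gamma$ is Zariski dense in $G^{\rm der}$, which acts transitively on $\check D$. This is a contradiction.

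So $d$ is bounded on $\Xi$. Then $h$ is bounded too, and $\Xi$ is finite by Northcott's theorem. ∎

**Proof of Theorem D.** The group $M$ is normal in $G^{\rm der}$, and its Lie algebra contains every $N_t$. So $M=G^{\rm der}$.

Let $\Xi$ be the set of $s$ with $\dim S_s\le\dim S-2$. It is Galois-stable, since conjugates of special subvarieties are special. Recall that $\dim S=\dim\mathfrak g^{-1,1}$ and $\dim S_s=\dim\mathfrak g_s^{-1,1}$.

For $s\in\Xi$, the map $G_s\to G^{\rm ad}$ is not surjective. By the Goursat–Ribet lemma, it already fails to be surjective onto one simple factor or onto a product of two. So $s$ is exceptional for some $t$, and Theorem C gives $h\ll d^{O(1)}$ on $\Xi$.

Take $W=\operatorname{End}(\operatorname{End}\Lambda)$. Any $\eta\in\mathfrak a_s$ normalises $\mathfrak g_{s,\mathbb C}$, which contains the derivative $\dot\mu$ of the Hodge cocharacter. So $\eta=[\eta,\dot\mu]\in\mathfrak g_s^{-1,1}$. Thus $\mathfrak a_s$ has codimension at least two, and Proposition 7.1 applies.

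For the last assertion, a connected Shimura variety of abelian type is related to a special subvariety of some $\mathcal A_g$, with the same adjoint group, by a finite correspondence over $\overline{\mathbb Q}$. This correspondence preserves special subvarieties and completeness of curves. So we may assume that the curve lies in $\mathcal A_g$.

Let $C$ be the normalisation of a component of its preimage at level 3, and take $t\in\overline C\smallsetminus C$. If $N_t=0$, then $A$ has good reduction at $t$, and the finite map $C\to\mathcal A_g$ extends over $t$. This contradicts properness of that map. So the unique simple factor degenerates at $t$. ∎

**Proof of Theorem A.** By Theorem D, it suffices to recall why $\mathcal A_g$ has no special divisors for $g\ge3$.

The tangent space of a special subvariety is a space $\mathfrak a$ of symmetric $g\times g$ matrices. It is stable under the operators $V\mapsto P\bar QV+V\bar QP$ for $P,Q\in\mathfrak a$. This family of operators is closed under adjoints. So if $\mathfrak a=B^\perp$ is a hyperplane, each operator preserves the line $\mathbb CB$.

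After a unitary change of basis, $B$ is diagonal with $B_{11}\ne0$. Taking $P=Q=E_{1j}+E_{j1}$ for $j=2,3$ shows that $B\in\mathbb CE_{11}$. The operator with $P=E_{22}$ and $Q=E_{12}+E_{21}$ then does not preserve $\mathbb CB$, a contradiction. ∎

Cases 3 and 4 of §1.3 follow from Lemma 6.1(b) and (a) respectively, together with Proposition 7.1 for $W=\operatorname{End}\Lambda$. In those cases $\mathfrak a_s$ is the tangent space of a proper special subvariety of PEL type, so it has codimension at least two. Case 2 is Lemma 6.1(a).

**Proof of Theorem B.** Pass to a smooth cover $C$ of $Z$ carrying $A=A_1\times A_2$ with level 3 structure. The hypotheses give $G^{\rm der}=\mathrm{Sp}_{2g}\times\mathrm{Sp}_{2g}$, and a point $t$ at which both factors degenerate. So $M=G^{\rm der}$.

The set $\Xi$ of points with isogenous fibres is Galois-stable. Each such point is algebraic, being isolated in the intersection of $Z$ with a special subvariety. By Lemma 6.1(c), $h\ll d^{O(1)}$ on $\Xi$.

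Take $W=\operatorname{End}\Lambda$. If $f\colon A_{1,s}\to A_{2,s}$ is an isogeny, then every $(\eta_1,\eta_2)\in\mathfrak a_s$ satisfies $\eta_2=f\eta_1f^{-1}$. So $\mathfrak a_s$ has codimension at least $g(g+1)/2\ge3$, and Proposition 7.1 shows that $\Xi$ is finite. ∎
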